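\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\title{The Minkowski--Hlawka theorem for round sets:\\
the optimal exponent is two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\it Abstract: Call a subset of $\R^n$ round if it is a union of balls whose
radii are a fixed fraction of its circumradius about the origin. We prove that
every round set of volume at most $cn^2$ contains no non-zero point of some
lattice of covolume $1$. We also construct a round symmetric star body of
volume at most $Cn^2\log n$ which contains a non-zero point of every such
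lattice. The first result extends Klartag's theorem on the ball to sets without
convexity or symmetry. The second shows that the Minkowski--Hlawka theorem for
star bodies is sharp up to a polynomial factor.}\footnote{Math. class.: 11H16,
11H31, 60H30. Keywords: Minkowski--Hlawka theorem, star body, critical
determinant, Hermite constant.}

\section{Introduction and main results}

A lattice $\Lambda\subset\R^n$ is {\it admissible} for a set $S\subset\R^n$ if
$S$ contains no non-zero point of $\Lambda$. For a bounded Borel set $S$ put
$$Q(S)=\sup\left\{\frac{\vol(S)}{\vol(\R^n/\Lambda)}\ :\
\Lambda\hbox{ is admissible for }S\right\}.$$
For the open Euclidean unit ball $B$ one has
$$Q(B)=2^n\Delta_n=\gamma_n^{n/2}\vol(B),$$
where $\Delta_n$ is the largest density of a lattice packing of balls and
$\gamma_n$ is Hermite's constant.

The Minkowski--Hlawka theorem \cite{H} gives $Q(S)\geq1$ for all $S$ of
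positive volume, and $Q(S)\geq2\zeta(n)$ for symmetric star bodies. Bacher
\cite{Ba} derived it for the ball from an inequality between $\gamma_{n-1}$
and $\gamma_n$, by building a lattice one dimension at a time, and obtained
$Q(B)\geq23.13$ for large $n$. Rogers \cite{R1} had proved $Q(B)\geq cn$, and
Schmidt \cite{Sch} had proved $Q(S)\geq cn$ for general sets. Klartag
\cite{K} reached $Q(B)\geq cn^2$ by a random evolution of ellipsoids.
Cyclotomic symmetries give a further factor $\log\log n$ for the ball
\cite{AGZ,GGS}. In the other direction, the earlier upper bounds for
$\inf_SQ(S)$ known to us come from sphere packing \cite{KL,Z} and are
exponential in $n$.

We ask how far the Minkowski--Hlawka theorem can be improved. For the following
class of sets we give the answer up to a factor $\log n$. Let
$0<\epsilon\leq1$. A non-empty set $S\subset\R^n$ is {\it $\epsilon$-round}
if, for some $R>0$, it is contained in $RB$ and is a union of open balls of
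radius $\epsilon R$. The balls may be infinite in number and may overlap in
any way.

Throughout, $n\geq2$, and $c,C,C_1,\dots$ are positive absolute constants.

\begin{thm}\label{lower}
Every $\epsilon$-round set $S\subset\R^n$ with
$\vol(S)\leq c\,\epsilon^{16}n^2$ has an admissible lattice of covolume $1$.
Consequently $Q(S)\geq c\,\epsilon^{16}n^2$ for every $\epsilon$-round set.
\end{thm}

\begin{thm}\label{upper}
Let $K\subset\R^n$ be an open symmetric convex body of volume $2$. There is a
symmetric star body $S$ with
$$K\subset S\subset4K,\qquad\vol(S)\leq Cn^2\log n,$$
which contains a non-zero point of every lattice of covolume at most $1$.
Moreover, $S$ is a union of translates of $\frac14K$.
\end{thm}

If $K$ is a ball, the body $S$ of Theorem \ref{upper} is $\frac1{16}$-round.
The two theorems therefore combine as follows.

\begin{cor}\label{both}
For $0<\epsilon\leq\frac1{16}$ we have
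$$c\,\epsilon^{16}n^2\ \leq\ \inf_SQ(S)\ \leq\ Cn^2\log n,$$
where $S$ runs either over all $\epsilon$-round subsets of $\R^n$ or over all
$\epsilon$-round symmetric star bodies.
\end{cor}

\begin{rem}
(i) The ball is $1$-round, so Theorem \ref{lower} contains a new proof of
Klartag's bound $\Delta_n\geq cn^22^{-n}$. It does not improve the record
\cite{GGS} for the ball itself. Corollary \ref{both} shows that the exponent
$2$ requires neither convexity nor symmetry, and that no argument valid for
all round star bodies can raise it.

(ii) By Theorem \ref{upper} and Schmidt's theorem, the best constant in the
Minkowski--Hlawka theorem for arbitrary star bodies lies between $cn$ and
$Cn^2\log n$.

(iii) Star bodies of bounded curvature are round. Let $F(x)\geq|x|$ be
positively homogeneous of degree one and of class $C^2$ away from $0$. Suppose
that the Hessian of $F^2/2$ is at most $L$ times the identity. Then
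$S=\{F<1\}\subset B$ is $\frac1L$-round. Indeed, the gradient of $F^2/2$ has
length at least $1$ on $\partial S$ by Euler's identity. Taylor's formula then
gives an inscribed ball of radius $1/L$ at each boundary point.

(iv) Theorem \ref{lower} also yields dense packings with prescribed holes.
Given $a_1,\dots,a_N\in\rho B$, apply it to $B\cup\bigcup_i(a_i+B)$. One gets
a lattice of packing density at least $c(1+\rho)^{-16}n^22^{-n}/(N+1)$ whose
non-zero points are at distance at least $1$ from each of $0,a_1,\dots,a_N$.
\end{rem}

Klartag's proof keeps lattice points exactly on the boundary of a moving
ellipsoid, which is a linear condition on a quadratic form. A general round
set offers no such linear structure. We apply instead a Gaussian random shear
to a lattice and reveal the shear gradually. We follow the conditional
probability that each lattice point ends up near $S$, and we reveal less in
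those directions where one of these probabilities threatens to become large.
At the end all the probabilities are below $1/4$, and so little randomness is
left that the conditional mean of the shear gives an admissible lattice.

Restricting a random walk when a constraint becomes tight is an idea of Lovett
and Meka \cite{LM}, brought to lattices in \cite{K}. The gradual decomposition
of a Gaussian measure is a form of Eldan's stochastic localization \cite{E};
it was combined with linear constraints in \cite{K2}. Our constraints only
slow the process down. This lets us bound the remaining randomness at all
lattice points simultaneously. Theorem \ref{upper} rests on the identity in
Siegel's proof \cite{S1} of Minkowski's theorem and on random sampling, as for
$\varepsilon$-nets \cite{HW}.

Section \ref{secdef} fixes notation and recalls two classical facts.
Section \ref{secshear} states our main tool, Theorem \ref{tool}, and deduces
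Theorem \ref{lower} from it. Theorem \ref{tool} is proved in
Section \ref{sectool}. Section \ref{secupper}, which can be read on its own,
proves Theorem \ref{upper}. Open questions are collected in
Section \ref{secfinal}.

\section{Definitions}\label{secdef}

A {\it star body} is a set $\{F<1\}$, where $F$ is continuous, positively
homogeneous of degree one and positive away from $0$. It is {\it symmetric} if
$F$ is even. A finite union of bounded open convex sets containing $0$ is a
star body.

For a matrix $M$ we write $|M|$ for the Hilbert--Schmidt norm and $\|M\|$ for
the operator norm. For symmetric operators, $M\preceq M'$ means that $M'-M$ is
positive semidefinite. The centered Gaussian law with covariance $\Sigma$ is
denoted by $\mathcal N(0,\Sigma)$.

A {\it random lattice} is a lattice of covolume $1$ chosen according to the
$\mathrm{SL}_n(\R)$-invariant probability measure.

\begin{prop}\label{moments}
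Let $n\geq4$, let $f$ be a bounded integrable Borel function on $\R^n$ and let
$\Lambda$ be a random lattice. Then $\sum_{x\in\Lambda\setminus\{0\}}f(x)$ has
mean $\int f$ and variance at most $6\int f^2$.
\end{prop}

\noindent{\bf Proof} The mean is given by Siegel's theorem \cite{S2}. By
Rogers' formula \cite{R2} the variance equals $\sum\int f(px)f(qx)\,dx$,
summed over coprime integers $p\neq0$, $q\geq1$. Each term is at most
$|pq|^{-n/2}\int f^2$ by the Cauchy--Schwarz inequality, and $2\zeta(2)^2<6$.
\hfill$\Box$

\medskip
The next inequality goes back to Kneser \cite{Kn}.

\begin{prop}\label{parallel}
For bounded $A\subset\R^n$, $r>0$ and $\lambda\geq1$ we have
$\vol(A+\lambda rB)\leq\lambda^n\vol(A+rB)$.
\end{prop}

\noindent{\bf Proof} Suppose that $A$ is finite and let $U$ be the Voronoi
cell of $a\in A$. The homothety with center $a$ and ratio $1/\lambda$ maps
$U\cap(a+\lambda rB)$ into $U\cap(a+rB)$. Summing over $a$ gives the
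inequality. For general $A$, exhaust a countable dense subset by finite sets.
\hfill$\Box$

\section{Gaussian shears}\label{secshear}

Put $m=\lfloor n/2\rfloor$ and $k=n-m$, and write points of $\R^n$ as
$x=(y,z)$ with $y\in\R^m$ and $z\in\R^k$. Let $P_x$ be the $k\times k$ matrix
$zz^t/|z|^2$, with $P_x=0$ if $z=0$. Let $\mathcal M$ be the Euclidean space
of real $m\times k$ matrices. Given $\sigma>0$, each $M\in\mathcal M$ defines
a {\it shear}
$$\tau_M(y,z)=(y+\sigma Mz,\ z).$$
Shears have determinant $1$, do not change $P_x$, and satisfy
$\tau_M\tau_{M'}=\tau_{M+M'}$.

Given a Borel set $Y\subset\R^n$ and $s>0$, put
\begin{equation}\label{defh}
h_s(x)=\PP(\tau_Gx\in Y)^2,\qquad G\sim\mathcal N(0,sI)\hbox{ in }\mathcal M.
\end{equation}

\begin{thm}\label{tool}
Let $0<s_0<T$ and let $X\subset\R^n$ be a finite set on which $h_T\leq1/64$.
For $0<s\leq T$ and $G\sim\mathcal N(0,(T-s)I)$ put
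$$\alpha(s)=\E\,\Big\|\sum_{x\in X}h_s(\tau_Gx)P_x\Big\|,\qquad
\nu(s)=\E\sum_{x\in X}h_s(\tau_Gx),$$
and let $J_1=\int_0^Te^s\alpha(s)\,ds$ and $J_2=\int_0^Te^{3s}\nu(s)\,ds$.

Then there are a matrix $M\in\mathcal M$ with $|M|^2\leq3Tmk$ and a centered
Gaussian random element $G_*$ of $\mathcal M$ such that

\smallskip
(i) $\PP(\tau_{M+G_*}x\in Y)<1/4$ for every $x\in X$;

\smallskip
(ii) $\|\E\,G_*^tG_*\|\leq s_0m+C_1(J_1+\sqrt{J_2})/s_0$.
\end{thm}

We postpone the proof to Section \ref{sectool}. Theorem \ref{tool} holds for
any Borel set $Y$. Roundness is used to estimate $J_1$ and $J_2$, and to pass
from $M+G_*$ to $M$.

\subsection{Two auxiliary results}

The first lemma says that a bounded set is quickly diluted by Gaussian noise.

\begin{lem}\label{heat}
Let $D\subset\R^m$ be a Borel subset of $\{|y|\leq\rho\}$, and let $\varphi_a$
be the density of $\mathcal N(0,aI)$. If $0<\theta\leq m/8$ and
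$a\geq8\theta\rho^2/m^2$, then
$$\int(\varphi_a*1_D)^2\leq e^{-\theta}\vol(D).$$
\end{lem}

\noindent{\bf Proof} The left side is non-increasing in $a$, so we may take
$a=8\theta\rho^2/m^2$. Then $\delta=ma/\rho^2\leq1$. Let
$\psi(y)=\exp(-m|y|^2/4\rho^2)$. From
$2\leq\psi(y)/\psi(y')+\psi(y')/\psi(y)$ we get
$$\int(\varphi_a*1_D)^2=\int_D\int_D\varphi_{2a}(y-y')\,dy\,dy'
\leq\int_D\frac{\varphi_{2a}*\psi}{\psi}.$$
For $|y|\leq\rho$, since $\log(1+\delta)\geq\delta/(1+\delta)$, the last
integrand is
$$(1+\delta)^{-m/2}\exp\Big(\frac{m|y|^2}{4\rho^2}\cdot\frac\delta{1+\delta}\Big)
\leq\exp\Big(-\frac{m\delta}{4(1+\delta)}\Big)\leq e^{-m\delta/8}=e^{-\theta}.$$
\hfill$\Box$

\medskip
A shear hardly moves points with small $z$. Such points form a negligible part
of any union of balls.

\begin{lem}\label{thin}
If $Y=A+rB$ with $A$ bounded, then
$\vol(Y\cap\{|z|<r/5\})\leq2^{-m}\vol(Y)$.
\end{lem}

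\noindent{\bf Proof} Let $A'$ and $B'$ be the projections of $A$ and $B$ to
$\R^m$, and let $V_k$ be the volume of the unit ball of $\R^k$. Above each
point of $A'+\frac r2B'$, the fibre of $Y$ contains a ball of radius
$\frac45r$. Hence
$$\vol(Y)\geq\vol(A'+\tfrac r2B')\,(\tfrac45r)^kV_k.$$
The set to be estimated has volume at most $\vol(A'+rB')(r/5)^kV_k$. By
Proposition \ref{parallel} in $\R^m$, the ratio is at most
$2^m4^{-k}\leq2^{-m}$.\hfill$\Box$

\subsection{Proof of Theorem \ref{lower}}

The second assertion follows from the first by scaling. Write
$S=A+rB\subset RB$ with $r=\epsilon R$. If $\vol(S)<1$, the Minkowski--Hlawka
theorem applies. Otherwise $n\geq c^{-1/2}$. By taking $c$ small we may thus
assume that $n$ exceeds any given absolute constant.

Put
$$Y=A+(1+\tfrac1n)rB\subset2RB,\qquad W=\vol(Y).$$
By Proposition \ref{parallel},
\begin{equation}\label{W}
W\leq e\,c\,\epsilon^{16}n^2\leq\epsilon^4n^2.
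\end{equation}
Choose orthonormal coordinates in which $\int_Yxx^t\,dx$ is diagonal with
non-increasing entries. Its trace is at most $4R^2W$, so
\begin{equation}\label{iso}
\Big\|\int_Yzz^t\,dx\Big\|\leq\frac{4R^2W}{m+1}\leq\frac{8R^2W}n.
\end{equation}
We use the parameters
$$\sigma=\frac{60}{\epsilon m},\qquad T=\log n,\qquad s_0=10^{-5}\epsilon^4.$$

\medskip\noindent{\it Step 1: integrals of $h_s$.}
Let $0<s\leq T$. As $n$ is large, $4s\leq m/8$ and $2^{-m}\leq e^{-4s}/n$.
Let $Y_z\subset\R^m$ be the fibre of $Y$ at $z\neq0$. Then
$h_s(\cdot,z)=(\varphi_a*1_{Y_z})^2$ with $a=s\sigma^2|z|^2$, so always
$\int h_s(y,z)\,dy\leq\vol(Y_z)$. If $|z|\geq r/5$, then $a\geq144sR^2/m^2$.
In that case Lemma \ref{heat} with $\rho=2R$ and $\theta=4s$ gives
$$\int h_s(y,z)\,dy\leq e^{-4s}\vol(Y_z).$$
By Lemma \ref{thin}, the region $|z|<r/5$ contributes at most $2^{-m}W$ to
$\int h_s$. Using (\ref{iso}) and (\ref{W}) we obtain
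\begin{gather*}
\int h_s\leq2We^{-4s},\\
\Big\|\int h_s(x)P_x\,dx\Big\|\leq
e^{-4s}\,\frac{25}{r^2}\cdot\frac{8R^2W}n+2^{-m}W\leq201\sqrt W\,e^{-4s}.
\end{gather*}

\noindent{\it Step 2: choice of a lattice.}
Let $\Lambda$ be a random lattice. Apply Proposition \ref{moments} to $h_s$
and to each entry of $h_s(x)P_x$. Since $|P_x|\leq1$ and $h_s\leq1$, the
variances of the entries add up to at most $12We^{-4s}$. Therefore
\begin{equation}\label{means}
\E\sum_{x\in\Lambda\setminus\{0\}}h_s(x)\leq2We^{-4s},\qquad
\E\,\Big\|\sum_{x\in\Lambda\setminus\{0\}}h_s(x)P_x\Big\|
\leq205\sqrt W\,e^{-2s}.
\end{equation}
Define $J_1(\Lambda)$ and $J_2(\Lambda)$ as in Theorem \ref{tool}, with
$\Lambda\setminus\{0\}$ in place of $X$. For each fixed $G$, the lattice
$\tau_G\Lambda$ has the same law as $\Lambda$. Hence (\ref{means}) gives
$\E J_1(\Lambda)\leq205\sqrt W$ and $\E J_2(\Lambda)\leq2W$. It also shows
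that $h_T$ exceeds $1/64$ somewhere on $\Lambda\setminus\{0\}$ with
probability at most $128Wn^{-4}<1/4$. By Markov's inequality we can fix a
lattice $\Lambda$ of covolume $1$ with
$$J_1(\Lambda)\leq820\sqrt W,\qquad J_2(\Lambda)\leq8W,\qquad
h_T\leq\tfrac1{64}\hbox{ on }\Lambda\setminus\{0\}.$$

Let $X$ be the set of non-zero points of $\Lambda$ of length at most
$R(1+\sigma\sqrt{3Tmk})$. Passing to a subset can only decrease $J_1$ and
$J_2$. Theorem \ref{tool} thus provides $M$ and $G_*$ satisfying (i) and
$$\|\E\,G_*^tG_*\|\leq s_0m+\frac{C_2\sqrt W}{s_0}
\leq(10^{-5}+C_3\sqrt c\,)\,\epsilon^4n.$$
If $c$ is small enough, it follows from $m\geq n/3$ that
\begin{equation}\label{small}
\|\E\,G_*^tG_*\|\leq\frac{\epsilon^4n}{32400}\leq\frac{\epsilon^2}{n\sigma^2}.
\end{equation}

\noindent{\it Step 3: the lattice $\tau_M\Lambda$ is admissible for $S$.}
Suppose that $x=(y,z)\in\Lambda\setminus\{0\}$ and that $x'=\tau_Mx$ lies in
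$S$. Then $|z|\leq|x'|<R$, and $x\in X$ by the bound on $|M|$. Choose $a\in A$
with $|x'-a|<r$. We have $\tau_{M+G_*}x=x'+\xi$ with $\xi=(\sigma G_*z,0)$,
and (\ref{small}) gives $\E|\xi|^2\leq r^2/n$.

Thus $|\xi|^2\leq2r^2/n$ with probability at least $1/2$. Since $\xi$ and
$-\xi$ have the same law, with probability at least $1/4$ we have both
$|\xi|^2\leq2r^2/n$ and $\langle x'-a,\xi\rangle\leq0$. On this event
$$|x'+\xi-a|^2<r^2+2r^2/n\leq(1+\tfrac1n)^2r^2,$$
so $\tau_{M+G_*}x\in Y$. This contradicts (i). The lattice $\tau_M\Lambda$ is
therefore admissible, and it has covolume $1$.\hfill$\Box$

\section{Proof of Theorem \ref{tool}}\label{sectool}

\subsection{The process}

For $x\in X$, $M\in\mathcal M$ and a positive definite operator $\Sigma$ on
$\mathcal M$, put
$$v_x(M,\Sigma)=8\,\PP(\tau_{M+G}x\in Y),\qquad G\sim\mathcal N(0,\Sigma).$$
This is a smooth function of $(M,\Sigma)$. It satisfies the heat equation: its
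derivative with respect to $\Sigma$ in a symmetric direction $U$ is
$\frac12\tr(U\nabla_M^2v_x)$.

Let $g_x=\nabla_Mv_x\in\mathcal M$. Differentiating the Gaussian density and
applying the Cauchy--Schwarz inequality gives
$\langle g_x,\xi\rangle^2\leq64\langle\xi,\Sigma^{-1}\xi\rangle$ for all
$\xi\in\mathcal M$. Since $v_x$ depends on $M$ only through $Mz$, the matrix
$g_x$ has the form $az^t$ with $a\in\R^m$. Hence
\begin{equation}\label{grad}
g_x^tg_x=|g_x|^2P_x\preceq\frac{64}{s_0}P_x\qquad
\hbox{whenever }\Sigma\succeq s_0I.
\end{equation}

For $v<2$ define the $C^2$ functions
$$\phi(v)=\frac{\max(v-1,0)^3}{(2-v)^2},\qquad b(v)=v^2+\phi(v).$$
At $v=2$ the functions $\phi,\phi',\phi''$ have poles of orders $2,3,4$, and
$b\geq1$ on $[1,2)$. We can therefore fix an absolute constant $\lambda>0$
such that
\begin{equation}\label{barrier}
|\phi''|\leq\lambda b^2,\qquad
\phi'^2+\phi|\phi''|\leq\lambda b\,(v^2+\phi^2)\qquad\hbox{on }[1,2).
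\end{equation}

On the open set of pairs $(M,\Sigma)$ for which all $v_x<2$, define operators
on $\mathcal M$ by
$$\Theta=\lambda\sum_{x\in X}b(v_x)\,g_x\otimes g_x,\qquad U=(I+\Theta)^{-1}.$$
They satisfy $0\preceq U\preceq I$ and $I-U\preceq\Theta$. Let $\beta_t$ be a
standard Brownian motion in $\mathcal M$. For $0\leq t\leq t_1=T-s_0$ consider
the equation
\begin{equation}\label{sde}
dM_t=U^{1/2}\,d\beta_t,\qquad d\Sigma_t=-U\,dt,\qquad M_0=0,\quad\Sigma_0=TI,
\end{equation}
where $U$ is evaluated at $(M_t,\Sigma_t)$. From now on $v_x$, $g_x$ and
$\Theta$ are evaluated there too.

Initially $v_x=8\sqrt{h_T(x)}\leq1$, so $\phi(v_x)=0$. The coefficients of
(\ref{sde}) are locally Lipschitz and bounded, and
$\Sigma_t\succeq(T-t)I\succeq s_0I$. The solution thus exists up to time
$t_1$ unless some $v_x$ approaches $2$. By It\^o's formula and the heat
equation,
$$dv_x=\langle g_x,U^{1/2}d\beta_t\rangle.$$

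The reason for our choice of $U$ is the following inequality.

\begin{lem}\label{damp}
Let $c_x$ be real numbers, and let the sums below run over the $x\in X$ with
$v_x>1$. Then $g=\sum c_xg_x$ satisfies
$$\langle g,Ug\rangle\leq\sum\frac{c_x^2}{\lambda b(v_x)}.$$
\end{lem}

\noindent{\bf Proof} Put $w=Ug$. The Cauchy--Schwarz inequality gives
$$\langle g,w\rangle^2\leq
\Big(\sum\frac{c_x^2}{\lambda b(v_x)}\Big)\langle w,\Theta w\rangle,$$
and $\langle w,\Theta w\rangle\leq\langle w,(I+\Theta)w\rangle
=\langle g,w\rangle$.\hfill$\Box$

\medskip
In particular $\langle g_x,Ug_x\rangle\leq1/(\lambda b(v_x))$ when $v_x>1$.
When $v_x\leq1$, both $\phi'$ and $\phi''$ vanish. It\^o's formula and
(\ref{barrier}) now give
\begin{align}
\hbox{drift of }\phi(v_x)&\leq v_x^2+\phi(v_x),\label{drift1}\\
\hbox{drift of }\phi(v_x)^2&\leq v_x^2+\phi(v_x)^2.\label{drift2}
\end{align}

Stop the process at time $t_1$, or earlier if some $v_x$ reaches $2-1/j$,
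where $j\geq2$. By (\ref{drift2}) and Gronwall's lemma, the expectation of
$\sum_x\phi(v_x)^2$ for the stopped process is at most $4e^T\,\#X$ at all
times. Since $\phi(2-1/j)\to\infty$, the probability of reaching the level
$2-1/j$ tends to $0$. Thus, almost surely, the solution exists on $[0,t_1]$
and
\begin{equation}\label{below}
v_x<2\qquad\hbox{for all }x\in X\hbox{ and all }t\leq t_1.
\end{equation}
Put
$$p(t)=\E\sum_x\phi(v_x)^2,\qquad q(t)=\E\sum_xv_x^2.$$
Letting $j\to\infty$ and using Fatou's lemma, we see that $p$ is bounded and
$p(t)\leq\int_0^t(p+q)$. Gronwall's lemma gives
\begin{equation}\label{pq}
\int_0^t(p+q)\leq\int_0^te^{t-t'}q(t')\,dt'.
\end{equation}

\subsection{Comparison with an unconstrained shear}

Put $H_t=\sum_xv_x^2P_x$.

\begin{lem}\label{free}
For $0\leq t\leq t_1$ and $s=T-t$ we have $q(t)\leq64\,\nu(s)$ and
$\E\|H_t\|\leq64\,\alpha(s)$.
\end{lem}

\noindent{\bf Proof} Let $Z\sim\mathcal N(0,I)$ be independent of $\beta$, and
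put $G=M_t+(\Sigma_t-sI)^{1/2}Z$. For $\xi\in\mathcal M$, It\^o's formula
shows that
$$\exp\Big(i\langle\xi,M_{t'}\rangle
-\tfrac12\langle\xi,(\Sigma_{t'}-sI)\xi\rangle\Big),\qquad0\leq t'\leq t,$$
is a bounded martingale. Comparing its expectations at $t'=t$ and $t'=0$ gives
$\E e^{i\langle\xi,G\rangle}=e^{-t|\xi|^2/2}$. Hence $G\sim\mathcal N(0,tI)$.

Splitting $\Sigma_t$ as $(\Sigma_t-sI)+sI$ and using (\ref{defh}), we find
$v_x=8\,\E_Z\sqrt{h_s(\tau_Gx)}$ at time $t$. Thus
$v_x^2\leq64\,\E_Zh_s(\tau_Gx)$. The first claim follows by summing. The
second follows because the $P_x$ are positive semidefinite and the norm is
convex.\hfill$\Box$

\subsection{The remaining covariance}

Define the positive semidefinite $k\times k$ matrices
$$\Phi_t=\sum_x\phi(v_x)P_x,\qquad
\Psi_t=\int_0^t(H_{t'}+\Phi_{t'})\,dt',$$
and the symmetric matrix $N_t=\sum_xP_x\int_0^t\phi'(v_x)\,dv_x$. By
(\ref{drift1}) and $\Phi_0=0$ we have $\Phi_t\preceq\Psi_t+N_t$. Hence
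$\frac d{dt}(e^{-t}\Psi_t)\preceq e^{-t}(H_t+N_t)$, and so
\begin{equation}\label{Psi}
\|\Psi_{t_1}\|\leq\int_0^{t_1}e^{T-t}\big(\|H_t\|+|N_t|\big)\,dt.
\end{equation}

To bound $N_t$, apply the It\^o isometry and Lemma \ref{damp} to its $(i,j)$
entry, with $c_x=\phi'(v_x)(P_x)_{ij}$. Summing over $i,j$ and using
$|P_x|\leq1$ and (\ref{barrier}), we get
$$\E|N_t|^2\leq\E\int_0^t\sum_{x:\,v_x>1}\frac{\phi'(v_x)^2}{\lambda b(v_x)}\,dt'
\leq\int_0^t(p+q).$$
With $s=T-t$, inequality (\ref{pq}) and Lemma \ref{free} yield
$$\E|N_t|^2\leq64\int_s^Te^{s'-s}\nu(s')\,ds'\leq64\,e^{-3s}J_2.$$
Inserting this and Lemma \ref{free} into (\ref{Psi}) gives
$$\E\|\Psi_{t_1}\|\leq64J_1+16\sqrt{J_2}.$$
Moreover $\E|M_{t_1}|^2=\E\int_0^{t_1}\tr U\,dt\leq Tmk$. By Markov's
inequality there is an outcome of the process for which (\ref{below}) holds and
$$|M_{t_1}|^2\leq3Tmk,\qquad\|\Psi_{t_1}\|\leq192J_1+48\sqrt{J_2}.$$
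Fix such an outcome, and take $M=M_{t_1}$ and
$G_*\sim\mathcal N(0,\Sigma_{t_1})$. Assertion (i) is then (\ref{below}).

For (ii), observe that
$$\Sigma_{t_1}=s_0I+\int_0^{t_1}(I-U)\,dt\preceq s_0I+\int_0^{t_1}\Theta\,dt.$$
The map sending $\Sigma$ to $\E\,G^tG$, where $G\sim\mathcal N(0,\Sigma)$, is
linear and preserves the order $\preceq$. It sends $I$ to $mI$ and $g\otimes g$
to $g^tg$. By (\ref{grad}),
$$\E\,G_*^tG_*\preceq s_0mI+\frac{64\lambda}{s_0}
\int_0^{t_1}\sum_xb(v_x)P_x\,dt=s_0mI+\frac{64\lambda}{s_0}\Psi_{t_1}.$$
This proves (ii).\hfill$\Box$

\section{Proof of Theorem \ref{upper}}\label{secupper}

Let $\|\cdot\|_K$ be the norm with open unit ball $K$. Let $\mathcal L$ be the
set of lattices of covolume at most $1$ which are admissible for $K$. As $S$
will contain $K$, only these lattices need attention. Put
$\omega=\vol(\frac12K)=2^{1-n}$.

\subsection{Two auxiliary results}

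Let $u$ and $w$ be the uniform probability densities on $\frac12K$ and on $K$.
Let $a$ be a random point with density $u*w*w$, so that $\|a\|_K\leq5/2$.

\begin{lem}\label{hit}
For $\Lambda\in\mathcal L$, the set $a+\frac12K$ contains a non-zero point of
$\Lambda$ with probability at least $\omega/2$.
\end{lem}

\noindent{\bf Proof} Put $f=u*u*w*w$. A given point $x$ lies in $a+\frac12K$
with probability $\omega f(x)$. For distinct $x\in\Lambda$ these events are
disjoint, since $\Lambda$ is admissible for $K$. The probability density $u*w$
is even. Unfolding and the Cauchy--Schwarz inequality give
$$\sum_{x\in\Lambda}f(x)=\int_{\R^n/\Lambda}
\Big(\sum_{x\in\Lambda}(u*w)(\xi+x)\Big)^2d\xi
\geq\frac1{\vol(\R^n/\Lambda)}\geq1.$$
Finally $f(0)\leq\sup w=1/2$.\hfill$\Box$

\begin{lem}\label{net}
There is a subset $\mathcal L_0\subset\mathcal L$ with at most
$J=n(15n^2)^{2n^2}$ elements and the following property. For each
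$\Lambda\in\mathcal L$ there is $\Lambda'\in\mathcal L_0$ such that every
non-zero $x'\in\Lambda'\cap3K$ satisfies $\|x-x'\|_K<1/(2n)$ for some non-zero
$x\in\Lambda$.
\end{lem}

\noindent{\bf Proof} Let $\Lambda\in\mathcal L$. By Lemma \ref{hit}, the span
of $\Lambda\cap3K$ has some dimension $d\geq1$. Choose
$e_1,\dots,e_d\in\Lambda\cap3K$ spanning a parallelepiped of largest
$d$-dimensional volume, and put
$$\Gamma=\Big\{\ell\in\R^d\ :\ \sum\ell_ie_i\in\Lambda\Big\}\supset\Z^d.$$
By Cramer's rule, every point of $\Lambda\cap3K$ is of the form
$\sum\ell_ie_i$ with $\ell\in\Gamma$ and $\max_i|\ell_i|\leq1$.

A non-zero $\ell\in\Gamma$ has $\max_i|\ell_i|>1/(3n)$, because
$\|\sum\ell_ie_i\|_K\geq1$. The index of $\Z^d$ in $\Gamma$ is therefore at
most $(3n)^n$. The dual of $\Gamma$ is a sublattice of $\Z^d$ of the same
index. Its Hermite normal form has at most $(3n)^{n^2}$ possible diagonals,
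and each diagonal has at most $(3n)^{n^2}$ completions. For given $d$ there
are thus at most $(3n)^{2n^2}$ possibilities for $\Gamma$.

By the usual volume argument, $3K$ can be partitioned into at most
$(1+24n^2)^n\leq(5n)^{2n}$ pieces, each contained in a translate of
$K/(4n^2)$. Define the {\it type} of $\Lambda$ as the data consisting of $d$,
$\Gamma$ and the list of pieces containing $e_1,\dots,e_d$. There are at most
$J$ types. Let $\mathcal L_0$ contain one lattice of each type that occurs.

If $\Lambda$ and $\Lambda'$ have the same type, then
$\|e_i-e_i'\|_K<1/(2n^2)$ for all $i$. Given a non-zero
$x'=\sum\ell_ie_i'\in\Lambda'\cap3K$, the point $x=\sum\ell_ie_i$ has the
required properties.\hfill$\Box$

\subsection{Construction of the star body}

Take $N=\lfloor2\omega^{-1}\log J\rfloor+1$ independent copies $a_1,\dots,a_N$
of $a$. By Lemma \ref{hit}, the probability that some lattice of
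$\mathcal L_0$ is admissible for $\bigcup_i(a_i+\frac12K)$ is at most
$Je^{-N\omega/2}<1$. Fix points $a_i$ for which this does not happen.

The sets $a_i+\frac12K$ lie in $3K$. By Lemma \ref{net}, every lattice of
$\mathcal L$ therefore has a non-zero point in
$$\bigcup_i(a_i+\rho K),\qquad\hbox{where }\rho=\tfrac12(1+\tfrac1n).$$

It remains to make this set star-shaped. Let $D_i$ be the convex hull of
$a_i+\rho K$ and $\frac\rho2K$, that is,
$$D_i=\bigcup_{0\leq s\leq1}\big((1-s)a_i+(1-\tfrac s2)\rho K\big).$$
It is open, contains $0$, lies in $4K$ and is a union of translates of
$\frac14K$. Since $\|a_i\|_K\leq5/2$, the sets in this union with
$\frac j{10n}\leq s\leq\frac{j+1}{10n}$ all lie in one translate of
$(1-\frac j{20n}+\frac1{2n})\rho K$. Summing over $0\leq j<10n$, we get
$$\vol(D_i)\leq\omega\,(1+\tfrac1n)^n\,e^{1/2}\sum_{j\geq0}e^{-j/20}
\leq100\,\omega.$$
The set
$$S=K\cup\bigcup_{i=1}^N\big(D_i\cup(-D_i)\big)$$
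is a symmetric star body between $K$ and $4K$, and a union of translates of
$\frac14K$. It contains a non-zero point of every lattice of covolume at most
$1$. Its volume is at most
$$2+200N\omega\leq102+400\log J\leq Cn^2\log n.$$
\hfill$\Box$

\section{Final remarks}\label{secfinal}

The two exponents $2$ have the same origin: a lattice depends on about $n^2$
parameters. In Theorem \ref{lower} each endangered lattice point uses up about
one of them. In Theorem \ref{upper} each parameter has to be specified to
precision $n^{-O(1)}$, which accounts for the factor $\log n$. We do not know
whether this factor is needed in Corollary \ref{both}.

We have not optimized the power $\epsilon^{16}$. As it stands,
Theorem \ref{lower} improves the order of Schmidt's bound whenever
$\epsilon n^{1/16}\to\infty$. We expect $Q(S)\geq n^{2-o(1)}$ for all star
bodies, but have not proved it. Step 3 of the proof of Theorem \ref{lower}
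fails for sets made of thin sheets, and also at sharp corners. In particular
the theorem does not cover all convex bodies, for which Klartag \cite{K}
conjectured the bound $cn^2$.

Theorem \ref{upper} gives no upper bound for Hermite's constant. It does show
that a proof of $2^n\Delta_n/(n^2\log n)\to\infty$ must use some property of
the ball, such as its convexity or its symmetry group, that is not shared by
all $\frac1{16}$-round star bodies between $B$ and $4B$.

\end{document}
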